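\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\RP{\mathbb{RP}}
\def\CP{\mathbb{CP}}
\def\HP{\mathbb{HP}}
\def\OP{\mathbb{OP}}
\def\cat{\operatorname{cat}}
\def\dist{\operatorname{dist}}
\def\Tan{\operatorname{Tan}}
\def\Nor{\operatorname{Nor}}
\def\Var{\operatorname{Var}}
\def\N{\mathcal{N}}

\begin{document}

\title{Veronese embeddings maximise reach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Motivated by questions of Gromov and Petrunin, we study how large the reach of a subset of the Euclidean unit ball can be, given its topology. We show that a compact, connected set of Lusternik--Schnirelmann category $c\geq 1$ has reach at most $\sqrt{(c+1)/2c}$, whatever its dimension and that of the ball. Equality holds only for round spheres and for the Veronese embeddings of the real, complex, quaternionic and octonionic projective spaces. No smoothness is assumed.

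We also prove a pinching theorem, with the best constant: a set of cup length $c$ and reach greater than $\sqrt{(c+2)/(2c+2)}$ has a truncated polynomial cohomology ring. All three results hold with normal curvature in place of reach for immersions with the two-piece property, which answers Petrunin's question for that class in every dimension.
\end{abstract}

\noindent\textit{AMS Subject Classification.} Primary: 53A07, 55M30; Secondary: 53C42, 60G15.

\noindent\textit{Keywords.} Reach, critical radius, normal curvature, Veronese embedding, Lusternik--Schnirelmann category, pinching, rigidity.

\section{Introduction}

A closed manifold that is confined to a ball has to bend, and one expects that the richer its topology, the more it must either bend or crowd itself. Our aim is to find the exact form of this principle for the projective spaces, and to show that a single inequality lies behind all of them.

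\subsection{Manifolds in a ball}

Write $\kappa$ for the maximal normal curvature of a closed submanifold of a Euclidean unit ball, that is, the largest curvature of its geodesics when they are viewed as space curves. Gromov \cite{Gromov,GromovLectures} has asked how small $\kappa$ can be for a given manifold, if the dimension of the ball is unrestricted. Few exact answers are known. They include the tori \cite{PetruninTori} and the products $S^n\times S^1$ \cite{ChodoshLi}.

For the projective spaces $\RP^c$, $\CP^c$ and $\HP^c$ there is a natural candidate, the Veronese embedding, which sends a line to the orthogonal projection onto it. When centred and scaled to fit the unit ball, it has $\kappa=\rho_c$, where
\begin{equation}\label{rho}
\rho_c\ =\ \sqrt{\frac{2c}{c+1}}.
\end{equation}
Petrunin \cite{PetruninVeronese} asked, for all three families, whether this is optimal. He proved that it is for the projective planes, by showing that $\kappa<\rho_2$ forces the manifold to be a topological sphere. Chow and Wan \cite{ChowWan3} settled the case of $\RP^3$, using a systolic inequality for scalar curvature. In \cite{ChowWanC} they treated the complex and quaternionic spaces under additional hypotheses on the induced geometry. We know of no published result that covers any of the three families in general.

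\subsection{Reach}

Normal curvature is a local quantity, and does not notice when two far apart pieces of a manifold almost touch. The quantity that records both effects is Federer's reach \cite{Federer}, also called the critical radius or normal injectivity radius. This is the radius $\tau$ of the largest tube in which every point has a unique nearest point on the manifold. One always has $\tau\leq 1/\kappa$, and equality holds for the Veronese embeddings.

Petrunin's question therefore has a global counterpart, which is the subject of this paper: among all the embeddings of a projective space into a unit ball, does the Veronese embedding have the largest reach? Since reach is defined for arbitrary compact sets, we can allow competitors that are not smooth, or not even manifolds.

\subsection{Main results and structure of the paper}

Our main result is Theorem \ref{main}, which gives a positive answer in all cases. It says that every compact, connected, noncontractible subset $X$ of a unit ball satisfies
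\begin{equation}\label{intro:bound}
\tau(X)\ \leq\ \sqrt{\frac{c+1}{2c}},\qquad c=\cat(X),
\end{equation}
where $\cat$ is the Lusternik--Schnirelmann category, and that round spheres and Veronese embeddings are the only sets for which equality holds. The theorem also describes what happens between two consecutive values of the bound. If $X$ has cup length $c\geq1$ over a field $K$, and $\tau(X)>1/\rho_{c+1}$, then
\begin{equation}\label{intro:ring}
H^*(X;K)\ \cong\ K[w]/(w^{c+1}).
\end{equation}
For $c=1$ this is a homological analogue, for arbitrary sets, of Petrunin's sphere theorem. For larger $c$ it is a pinching theorem for projective spaces.

As for normal curvature, Theorem \ref{main} answers Petrunin's question for all embeddings without short bottlenecks, and Theorem \ref{tpp} answers it for all immersions with the two-piece property. We do not settle the normal curvature question for arbitrary immersions. The point at which our argument needs more than a curvature bound is explained at the end of Section \ref{sec:tpp}.

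The proofs turn topology into large families of mutually distant points, and then observe that a small ball has no room for them. The closest antecedent is \cite{PetruninVeronese}, where the absence of large triangles drives the sphere theorem, and where it is noted that the radius of the Veronese embedding is that of a regular simplex. Our use of semicircles in the equality case is an idea of Mendes \cite{Mendes,PetruninVeronese}. For \eqref{intro:ring} we multiply classes of the form $a\otimes1-1\otimes a$, a device familiar from Borsuk--Ulam arguments and from Farber's work on topological complexity \cite{Farber}.

Section \ref{sec:reach} collects what we need about reach and about the Veronese embeddings, and Section \ref{sec:main} states the main theorem. Section \ref{sec:geom} contains two elementary geometric lemmas. In Section \ref{sec:four} we state four further lemmas and deduce the theorem from them. After a reminder of some topology in Section \ref{sec:top}, these are proved in Sections \ref{sec:pf12}--\ref{sec:pf4}. Section \ref{sec:tpp} treats normal curvature, and Section \ref{sec:gauss} gives an application to Gaussian processes. One classical proof is left to an appendix.

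\section{Positive reach and the model spaces}
\label{sec:reach}

\subsection{The definition}

Let $X\subset\R^N$ be compact. Its reach, $\tau(X)$, is the supremum of those $r$ for which every $p$ with $\dist(p,X)<r$ has a unique nearest point $\xi(p)$ in $X$. It will be more convenient to fix the reach and let the ball vary, and so we adopt the following normalisation.

\begin{assumption}\label{ass:X}
$X\subset\R^N$ is compact, connected and nonempty, has reach at least $1$, and lies in the closed ball of radius $R$ about the origin.
\end{assumption}

The tangent cone $\Tan(y)$ at $y\in X$ consists of all limits of sequences $(z_j-y)/\varepsilon_j$, with $z_j\in X$ and $\varepsilon_j\downarrow0$. The normal cone $\Nor(y)$ consists of those $\nu$ with $\langle\nu,u\rangle\leq0$ for every $u\in\Tan(y)$. We shall use three facts from Theorems 4.8 and 4.18 of \cite{Federer}, valid when $\tau(X)\geq1$.
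\begin{itemize}
\item[(F1)] The map $\xi$ is continuous on $\{p:\dist(p,X)<1\}$.
\item[(F2)] $\Tan(y)$ is a closed convex cone, and $\xi(p)=y$ implies $p-y\in\Nor(y)$.
\item[(F3)] For all $y,z\in X$,
\begin{equation}\label{federer}
\dist\big(z-y,\Tan(y)\big)\ \leq\ \tfrac12|z-y|^2.
\end{equation}
Conversely, a compact set satisfying \eqref{federer} has reach at least $1$.
\end{itemize}
By (F1), $X$ is a retract of an open set. In particular, it is path connected.

\subsection{Reach and normal curvature}
\label{sec:bottleneck}

For a smooth closed submanifold the reach is realised in one of two ways \cite{Aamari}. Either $\tau=1/\kappa$, or there is a bottleneck, this being a chord of length $2\tau$ that is normal to the manifold at both ends. Thus, for an embedding with no doubly normal chord shorter than $2/\kappa$, every statement below about reach is also one about normal curvature.

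\subsection{The Veronese embeddings}
\label{sec:models}

For $c\geq2$, consider the Hermitian matrices of order $c+1$ over the reals, complex numbers or quaternions, or over the octonions if $c=2$, with inner product $2\operatorname{Re}\operatorname{tr}(AB)$. The idempotents of trace one form a copy of $\RP^c$, $\CP^c$, $\HP^c$ or $\OP^2$. Any set congruent to one of these will be called a \emph{model of rank $c$}. The models of rank one are the unit spheres of positive dimension.

A model of rank $c$ lies on a sphere of radius $\rho_c$, and all its geodesics are circles of radius one; see \cite[\S2]{Sakamoto}. Any two of its points $y,z$ therefore lie on a unit circle contained in it, and the distance from $z$ to the tangent line of this circle at $y$ is $\frac12|z-y|^2$. By (F3), the models have reach at least $1$.

They are also characterised by their geodesics, as follows.

\begin{theorem}[Little \cite{Little}, Sakamoto \cite{Sakamoto}]\label{LS}
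A closed, connected, smooth submanifold of $\R^N$ of positive dimension, all of whose geodesics are circles of radius one, is a model.
\end{theorem}

\section{Category, cup length, and the main theorem}
\label{sec:main}

\subsection{Two measures of topological complexity}

Call $U\subset X$ \emph{contractible in $X$} if its inclusion is homotopic to a constant map. The category $\cat(X)$ is the least $c$ for which $X$ can be covered by $c+1$ open sets, each contractible in $X$. The cup length of $X$ over a field $K$ is the largest number of positive degree classes in $H^*(X;K)$ that have a nonzero product.

Cup length never exceeds category. Both are equal to $1$ for a sphere, and both are equal to $c$ for a model of rank $c$, if we take $K=\mathbb Z/2$. The book \cite{CLOT} is a good source for all of this.

\subsection{Main result}

Recall that the numbers $\rho_c$ of \eqref{rho} increase from $\rho_1=1$ towards $\sqrt2$.

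\begin{theorem}\label{main}
Let $X$ satisfy Assumption \ref{ass:X}, and let $c\geq1$ be an integer.
\begin{itemize}
\item[(i)] If $\cat(X)\geq c$, then $R\geq\rho_c$.
\item[(ii)] If $\cat(X)\geq c$ and $R=\rho_c$, then $X$ is a model of rank $c$.
\item[(iii)] If $X$ has cup length at least $c$ over a field $K$, and $R<\rho_{c+1}$, then $H^*(X;K)\cong K[w]/(w^{c+1})$ for a homogeneous class $w$ of positive degree.
\end{itemize}
\end{theorem}

The models of rank $c$ show that (i) is sharp, and those of rank $c+1$ show that the inequality in (iii) cannot be relaxed. Since category is a homotopy invariant, rescaling gives the result of the title.

\begin{corollary}
Let $c\geq2$. A compact subset of a Euclidean unit ball that is homotopy equivalent to $\RP^c$, $\CP^c$ or $\HP^c$, or to $\OP^2$ if $c=2$, has reach at most $\sqrt{(c+1)/2c}$. Equality holds if, and only if, it is the image of the Veronese embedding inscribed in the unit sphere.
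\end{corollary}

\section{Two geometric lemmas}
\label{sec:geom}

Both lemmas of this section are classical. The first is the simplex bound from the theory of spherical codes \cite{Rankin}.

\begin{lemma}\label{simplex}
Let $c\geq1$, and suppose that $p_0,\dots,p_c\in\R^N$ satisfy $|p_i|\leq R$, and $\langle p_i,p_j\rangle\leq R^2-2$ for $i\neq j$. Then $R\geq\rho_c$. If $R=\rho_c$, then $\sum_ip_i=0$, and $|p_i-p_j|=2$ for $i\neq j$.
\end{lemma}

\begin{proof}
We have
\[
0\ \leq\ \Big|\sum_ip_i\Big|^2\ \leq\ (c+1)R^2+c(c+1)(R^2-2)\ =\ (c+1)^2(R^2-\rho_c^2).
\]
If $R=\rho_c$ then the sum vanishes and each of the assumed inequalities is an equality.
\end{proof}

The second is a special case of Schur's bow lemma. We need it for curves that are only $C^{1,1}$, and include the short proof in the Appendix.

\begin{lemma}\label{bow}
Let $\gamma:[0,\pi]\to\R^N$ have unit speed, with $\gamma'$ $1$-Lipschitz. Then
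\[
|\gamma(\pi)-\gamma(0)|\ \geq\ 2,\qquad\text{and}\qquad
\langle\gamma(t)-\gamma(0),\gamma'(t)\rangle\ \geq\ \sin t\quad\text{for all }t.
\]
If $|\gamma(\pi)-\gamma(0)|=2$, then $\gamma(t)=\gamma(0)+(\sin t)u+(1-\cos t)e$ for a pair of orthonormal vectors $u,e$.
\end{lemma}

\section{Four lemmas and the proof of the main theorem}
\label{sec:four}

Let $X$ be a compact, path connected subset of the ball of radius $R<\sqrt2$ about the origin, and set
\[
\N\ =\ \big\{(x,y)\in X\times X:\ \langle x,y\rangle>R^2-2\big\},\qquad
U_x\ =\ \{y:(x,y)\in\N\}.
\]
Then $\N$ is a symmetric, open neighbourhood of the diagonal, and
\begin{equation}\label{close}
|x-y|<2\qquad\text{for }(x,y)\in\N.
\end{equation}
We call $x$ and $y$ \emph{distant} if $(x,y)\notin\N$. Lemma \ref{simplex} limits the number of mutually distant points. To produce such points we shall use nothing more than the following property.

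\begin{assumption}\label{ass:H}
The two coordinate projections from $\N$ to $X$ are homotopic.
\end{assumption}

The first lemma says that reach supplies this property.

\begin{lemma}\label{lem:H}
If $X$ satisfies Assumption \ref{ass:X} with $R<\sqrt2$, then it satisfies Assumption \ref{ass:H}.
\end{lemma}

The next two pass from topology to distant points.

\begin{lemma}\label{lem:greedy}
Under Assumption \ref{ass:H}, every $U_x$ is contractible in $X$. If, in addition, $\cat(X)\geq c$, then every family of at most $c+1$ mutually distant points is contained in one of exactly $c+1$.
\end{lemma}

\begin{lemma}\label{lem:ring}
Under Assumption \ref{ass:H}, suppose that $X$ has cup length at least $c\geq1$ over $K$, and does not contain $c+2$ mutually distant points. Then $H^*(X;K)\cong K[w]/(w^{c+1})$.
\end{lemma}

The last is what allows us to dispense with smoothness.

\begin{lemma}\label{lem:smooth}
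Let $X$ satisfy Assumption \ref{ass:X} and have diameter in $(0,2]$. Suppose that every map $X\to X$ homotopic to the identity is onto. Then $X$ is a closed, smooth submanifold whose geodesics are circles of radius one.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\rho_c<\rho_{c+1}<\sqrt2$, we may assume throughout that $R<\sqrt2$, and so Lemma \ref{lem:H} applies.

For (i), Lemma \ref{lem:greedy} gives $c+1$ mutually distant points, and Lemma \ref{simplex} then gives $R\geq\rho_c$. For (iii), Lemma \ref{simplex} rules out $c+2$ mutually distant points, and Lemma \ref{lem:ring} applies.

For (ii), we check the hypotheses of Lemma \ref{lem:smooth}. A distant pair exists, and every such pair belongs to a family of $c+1$ mutually distant points. By the equality case of Lemma \ref{simplex}, its points are at distance $2$. Together with \eqref{close}, this shows that $X$ has diameter $2$.

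Now take $y\in X$, and choose $x_1,\dots,x_c$ so that $y,x_1,\dots,x_c$ are mutually distant. Any $z\in X$ outside $U_{x_1}\cup\dots\cup U_{x_c}$ is also distant from all the $x_i$, and so Lemma \ref{simplex} gives
\[
z\ =\ -(x_1+\dots+x_c)\ =\ y.
\]
Thus these $c$ sets cover $X\setminus\{y\}$. If $\phi:X\to X$ were homotopic to the identity and omitted $y$, then the $c$ open sets $\phi^{-1}(U_{x_i})$ would cover $X$. Each would be contractible in $X$, since its inclusion is homotopic to a map with values in $U_{x_i}$. This contradicts $\cat(X)\geq c$.

By Lemma \ref{lem:smooth} and Theorem \ref{LS}, $X$ is a model, of rank $c'$ say. Then $c'=\cat(X)\geq c$, while (i) gives $\rho_c=R\geq\rho_{c'}$. Hence $c'=c$.
\end{proof}

\section{Some standard topology}
\label{sec:top}

We use singular cohomology with coefficients in $K$, and say that a class vanishes on a set if its restriction to that set is zero. Two facts will be needed, for which see \cite[\S3.2]{Hatcher}.
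\begin{itemize}
\item[(T1)] If $a_1,\dots,a_m$ vanish on the open sets $V_1,\dots,V_m$, respectively, then $a_1\cdots a_m$ vanishes on $V_1\cup\dots\cup V_m$.
\item[(T2)] For any space $W$, the cross product $H^*(W)^{\otimes m}\to H^*(W^m)$ is an injective ring homomorphism, with the usual sign rule on the tensor product.
\end{itemize}
Injectivity in (T2) follows from the K\"unneth formula for homology over a field, and so needs no finiteness condition.

For $a\in H^*(W)$ we write $a_{(i)}$ for its pullback to $W^m$ under the projection onto the $i$-th factor.

\section{Proofs of Lemmas \ref{lem:H} and \ref{lem:greedy}}
\label{sec:pf12}

\begin{proof}[Proof of Lemma \ref{lem:H}]
If $(x,y)\in\N$ then, by \eqref{close}, each point of the segment from $x$ to $y$ is at distance less than $1$ from one of its ends. By (F1), the map $(x,y,t)\mapsto\xi((1-t)x+ty)$ is the required homotopy.
\end{proof}

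\begin{proof}[Proof of Lemma \ref{lem:greedy}]
On $\{x\}\times U_x$, one of the projections is constant and the other is the inclusion of $U_x$. This proves the first claim.

If $x_1,\dots,x_j$ are mutually distant and $j\leq c\leq\cat(X)$, then the sets $U_{x_1},\dots,U_{x_j}$ cannot cover $X$. Any point that they miss is distant from all the $x_i$, and can be added to the family. We repeat this until there are $c+1$ points.
\end{proof}

\section{Proof of Lemma \ref{lem:ring}}
\label{sec:pf3}

Write $A=H^*(X;K)$, and let $A^+$ be the ideal spanned by the classes of positive degree. We shall first find a class $w$ with $w^c\neq0$, and then show that it generates $A$.

Both steps use the same observation. Suppose that $W\subset X$ does not contain $m$ mutually distant points. Then $W^m$ is covered by the open sets $\{(x_i,x_j)\in\N\}$, $i<j$. By Assumption \ref{ass:H}, $a_{(i)}-a_{(j)}$ vanishes on the corresponding set for every $a\in A$. Hence, by (T1), for any choice of classes $a^{ij}\in A$,
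\begin{equation}\label{vanish}
\prod_{i<j}\big(a^{ij}_{(i)}-a^{ij}_{(j)}\big)\ =\ 0\qquad\text{in }H^*(W^m).
\end{equation}

\subsection{Finding the class $w$}

Since $\cat(X)\geq c$, Lemma \ref{lem:greedy} provides mutually distant points $x_1,\dots,x_{c-1}$, and the compact set
\[
Y\ =\ X\setminus\big(U_{x_1}\cup\dots\cup U_{x_{c-1}}\big)
\]
is not empty. (If $c=1$, then $Y=X$.) It does not contain three mutually distant points, since these, with the $x_i$, would make $c+2$. As distance in our sense is a closed condition, compactness shows that the same is true of some open neighbourhood $W$ of $Y$ in $X$.

Let $I$ be the image of $A^+$ in $H^*(W)$. We claim that
\begin{equation}\label{dimI}
\dim I\ \leq\ 1.
\end{equation}
A maximal family of mutually distant points of $W$ has at most two members, and so $W$ is covered by at most two of the sets $U_y$. By (T1), the product of any two elements of $I$ is zero. Now let $a,b\in I$ be homogeneous and nonzero. By \eqref{vanish} with $m=3$,
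\[
0\ =\ (a_{(1)}-a_{(2)})(a_{(2)}-a_{(3)})(b_{(3)}-b_{(1)})
\ =\ a_{(1)}a_{(2)}b_{(3)}-a_{(2)}a_{(3)}b_{(1)},
\]
since each of the other six terms repeats an index. By (T2), $a\otimes a\otimes b=\pm\, b\otimes a\otimes a$. Hence $a$ and $b$ are proportional, which proves \eqref{dimI}.

If $c=1$ then $W=X$, and the lemma is already proved. Assume from now on that $c\geq2$, and take homogeneous $b_1,\dots,b_c\in A^+$ with $b_1\cdots b_c\neq0$.

The sets $W,U_{x_1},\dots,U_{x_{c-1}}$ cover $X$. By (T1), a product of $c$ elements of $A^+$ is therefore zero as soon as one of them vanishes on $W$. In particular, no $b_i$ vanishes on $W$. Put $w=b_1$. By \eqref{dimI} we can write $b_i=\alpha_iw+n_i$, where $\alpha_i\in K$ and $n_i\in A^+$ vanishes on $W$. Expanding the product gives
\[
0\ \neq\ b_1\cdots b_c\ =\ \alpha_1\cdots\alpha_c\,w^c.
\]
Thus $w^c\neq0$. On the other hand, a maximal family of mutually distant points of $X$ has at most $c+1$ members, so that $\cat(X)\leq c$ and $w^{c+1}=0$.

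\subsection{Completing the proof}

Since $w^2\neq0$, either $w$ has even degree or $K$ has characteristic two. In both cases $w$ commutes with every class, and no signs will arise from reordering.

Consider the Vandermonde polynomial in $c+2$ variables, and its quotient by one factor:
\[
V\ =\ \prod_{0\leq i<j\leq c+1}(t_j-t_i)\ =\ \det\big(t_i^{\,k}\big)_{i,k=0}^{c+1},
\qquad Q\ =\ \frac{V}{t_1-t_0}.
\]
Regard these as polynomials in $t_2,\dots,t_{c+1}$. In the monomial $t_2t_3^2\cdots t_{c+1}^c$ the exponents $1,\dots,c$ have been used, leaving $0$ and $c+1$. Its coefficient in $V$ is therefore $\pm(t_1^{c+1}-t_0^{c+1})$, and its coefficient in $Q$ is
\begin{equation}\label{coefficient}
\pm\sum_{k=0}^ct_0^{\,k}t_1^{\,c-k}.
\end{equation}

Let $a\in A$ be arbitrary. Apply \eqref{vanish} to $X^{c+2}$, using $a$ for the pair $(0,1)$ and $w$ for every other pair. By (T2),
\begin{equation}\label{Qzero}
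(a_{(0)}-a_{(1)})\,Q(w_{(0)},\dots,w_{(c+1)})\ =\ 0\qquad\text{in }A^{\otimes(c+2)}.
\end{equation}
For $1\leq k\leq c$, choose a linear functional $\lambda_k:A\to K$ with $\lambda_k(w^k)=1$ that is zero in all degrees other than that of $w^k$. Applying $\lambda_1,\dots,\lambda_c$ to the factors numbered $2,\dots,c+1$ in \eqref{Qzero} extracts the coefficient \eqref{coefficient}, and leaves
\[
\sum_{k=0}^caw^k\otimes w^{c-k}\ =\ \sum_{k=0}^cw^k\otimes aw^{c-k}.
\]
Finally, applying $\lambda_c$ to the second factor gives
\[
a\ =\ \sum_{k=0}^c\lambda_c(aw^{c-k})\,w^k.
\]
Thus $A$ is spanned by $1,w,\dots,w^c$. These are nonzero and of different degrees, and $w^{c+1}=0$, so the lemma follows.\qed

\section{Proof of Lemma \ref{lem:smooth}}
\label{sec:pf4}

We gain regularity in stages. The first two lead to a $C^{1,1}$ manifold, and are close in spirit to Lytchak's characterisation of the manifolds among sets of positive reach \cite{Lytchak}. The diameter enters only afterwards.

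\subsection{The tangent cones are linear}

For $v\in\R^N$ with $|v|<1$, the map $z\mapsto\xi(z-v)$ is homotopic to the identity of $X$, and so is onto. Given $y\in X$, choose $z\in X$ with $\xi(z-v)=y$, and put $\nu=z-v-y$. By (F2), and since $y$ is no further from $z-v$ than $z$ is,
\begin{equation}\label{lift}
z=y+v+\nu\in X,\qquad\nu\in\Nor(y),\qquad|\nu|\leq|v|.
\end{equation}

Let $u\in\Tan(y)$, and apply \eqref{lift} with $v=-\varepsilon u$. Along some sequence $\varepsilon\downarrow0$, the vectors $\nu/\varepsilon$ converge to an $\eta\in\Nor(y)$, and then $\eta-u\in\Tan(y)$. Consequently
\[
|\eta|^2\ =\ \langle\eta,\eta-u\rangle+\langle\eta,u\rangle\ \leq\ 0,
\]
so that $-u\in\Tan(y)$. The convex cone $\Tan(y)$ is thus a linear subspace. We denote it by $T_y$, and the orthogonal projection onto it by $P_y$. Of course, $\Nor(y)=T_y^\perp$.

When $v\in T_y$, \eqref{federer} improves the last part of \eqref{lift} to
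\begin{equation}\label{lift2}
|\nu|\ \leq\ \tfrac12\big(|v|^2+|\nu|^2\big)\ \leq\ |v|^2.
\end{equation}

\subsection{$X$ is a $C^{1,1}$ manifold}
\label{sec:C11}

Take $y,y'\in X$ with $s=|y-y'|\in(0,1)$, and a unit vector $u\in T_y$. By \eqref{lift} and \eqref{lift2} there is a point $z=y+su+\nu$ of $X$ with $|\nu|\leq s^2$, and so with $|z-y'|\leq3s$. Writing $su=(z-y')-(y-y')-\nu$, and using \eqref{federer} twice at $y'$, we find that
\[
s\dist(u,T_{y'})\ \leq\ \tfrac92s^2+\tfrac12s^2+s^2\ =\ 6s^2.
\]
The same holds with $y$ and $y'$ interchanged, and therefore, in operator norm,
\begin{equation}\label{Plip}
\|P_y-P_{y'}\|\ \leq\ 12\,|y-y'|.
\end{equation}

Fix $r=1/30$. If $z,z'\in X$ are both at distance less than $r$ from $y$, then \eqref{federer} and \eqref{Plip} give
\[
|(\mathrm{Id}-P_y)(z-z')|\ \leq\ 13r\,|z-z'|\ \leq\ \tfrac12|z-z'|.
\]
Hence $z\mapsto P_y(z-y)$ is injective on this part of $X$, with a Lipschitz inverse. By \eqref{lift}, its image contains the open ball of radius $r/2$ in $T_y$. A neighbourhood of $y$ in $X$ is therefore the graph of a Lipschitz map $G$ from this ball to $T_y^\perp$.

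By \eqref{Plip}, for each $z$ on this graph, $T_z$ is the graph of a linear map $T_y\to T_y^\perp$ that depends in a Lipschitz manner on $z$. By \eqref{federer}, this linear map is the derivative of $G$. Thus $X$ is a closed $C^{1,1}$ submanifold. Its dimension is positive, as it is connected and is not a point.

\subsection{$X$ contains semicircles in all directions}

Call $y$ \emph{regular} if $P$ is differentiable at $y$. By Rademacher's theorem, almost every point is regular. At a regular point, the map $G$ above has a second derivative $B$ at the origin, which is a symmetric bilinear map $T_y\times T_y\to T_y^\perp$, and
\begin{equation}\label{taylor}
G(v)\ =\ \tfrac12B(v,v)+o(|v|^2).
\end{equation}
By \eqref{federer}, $|B(v,v)|\leq|v|^2$, and polarisation then gives $|B(u,v)|\leq|u||v|$.

The derivative of $P$ in the direction $u$ acts as $B(u,\cdot)$ on $T_y$, and as the adjoint of this map on $T_y^\perp$. Its norm is therefore at most $|u|$. The induced metric is continuous, and so mollifying $P$ in charts turns this almost everywhere bound into the statement that $P$ is $1$-Lipschitz along every unit speed curve in $X$.

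Now fix a regular point $y$, a unit vector $u\in T_y$, and a step $s=\pi/k<1$. Define a curve $\gamma_k:[0,\pi]\to X$, starting at $y$, by solving
\[
\gamma_k'\ =\ \frac{P_{\gamma_k}u_j}{|P_{\gamma_k}u_j|}\quad\text{on }[js,(j+1)s],\qquad j=0,\dots,k-1,
\]
where $u_0=u$ and, for $j\geq1$, $u_j$ is the final velocity on the preceding interval. The vector field is Lipschitz and tangent to $X$, and the denominator remains at least $1-s$. Thus $\gamma_k$ is well defined, and $\gamma_k'$ is continuous and $(1-s)^{-1}$-Lipschitz. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^1$ to a unit speed curve $\gamma$ in $X$, with $\gamma(0)=y$, $\gamma'(0)=u$, and $\gamma'$ $1$-Lipschitz.

Since $X$ has diameter at most $2$, Lemma \ref{bow} shows that
\[
\gamma(t)\ =\ y+(\sin t)u+(1-\cos t)e
\]
for some unit vector $e$. No point of $X$ is further than $y$ from $\gamma(\pi)=y+2e$, and so $e\in T_y^\perp$. Comparing with \eqref{taylor} as $t\to0$, we obtain $e=B(u,u)$.

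\subsection{Completing the proof}

Letting $u$ vary, and $t$ run over $[0,\pi/2)$, we see that $X$ contains the smooth graph
\[
\Gamma_y\ =\ \Big\{y+v+\frac{B(v,v)}{1+\sqrt{1-|v|^2}}\ :\ v\in T_y,\ |v|<1\Big\}.
\]
If $z\in X$ and $|z-y|<r/2$, then the point of $\Gamma_y$ over $P_y(z-y)$ is at distance less than $r$ from $y$. By the injectivity established in Section \ref{sec:C11}, it is $z$. Hence $X$ and $\Gamma_y$ agree in the ball of radius $r/2$ about $y$. As the regular points are dense, $X$ is smooth.

A unit speed geodesic of $X$ now satisfies $|\gamma''|=|B(\gamma',\gamma')|\leq1$. By Lemma \ref{bow} and the bound on the diameter, each of its arcs of length $\pi$ is a unit semicircle. The geodesic is therefore a unit circle.\qed

\section{Normal curvature and the two-piece property}
\label{sec:tpp}

We now return to the setting of Petrunin's question. An immersion $f:M\to\R^N$ has the \emph{two-piece property} if the preimage of every closed half-space is connected. Every tight immersion of a connected manifold has this property, and so, in particular, do the models; see \cite{CecilRyan}.

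\begin{theorem}\label{tpp}
Let $M$ be a closed, connected manifold of positive dimension, and let $f$ be a smooth immersion of $M$ into the closed ball of radius $R$ about the origin. Suppose that $f$ has normal curvature at most $1$ and the two-piece property. Then (i)--(iii) of Theorem \ref{main} hold with $M$ in place of $X$, the conclusion of (ii) being that $f$ embeds $M$ onto a model of rank $c$.
\end{theorem}

What is needed is a substitute for Lemma \ref{lem:H}.

\begin{lemma}\label{lem:tpp}
Under the conditions of Theorem \ref{tpp}, if $R<\sqrt2$, then $f$ is an embedding and $f(M)$ satisfies Assumption \ref{ass:H}.
\end{lemma}

\begin{proof}
Let $d$ be the induced distance on $M$, and set $E(x,y)=|f(x)-f(y)|^2$. Applying Lemma \ref{bow} to the images of geodesics, we see that
\begin{align}
d(x,y)=\pi\quad&\Longrightarrow\quad E(x,y)\geq4,\label{far}\\
0<d(x,y)<\pi\quad&\Longrightarrow\quad E(x,y)>0\ \text{ and }\ \nabla_yE(x,y)\neq0.\label{nocrit}
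\end{align}
Let $D=\{d<\pi,\ E<4\}\subset M\times M$.

For fixed $x$, consider the set of $y$ with $\langle f(x),f(y)\rangle>R^2-2$. This is either $M$ or the preimage of an open half-space. In the latter case it is an increasing union of connected sets, and so in both cases it is connected. It contains $x$, and $E(x,\cdot)<4$ on it. By \eqref{far} it contains no point at distance exactly $\pi$ from $x$, and hence none at a greater distance. We conclude that
\begin{equation}\label{ND}
\langle f(x),f(y)\rangle>R^2-2\quad\Longrightarrow\quad(x,y)\in D.
\end{equation}
If $f(x)=f(y)$, then \eqref{ND} applies, and \eqref{nocrit} gives $x=y$. Thus $f$ is an embedding, and it remains to show that the two projections $D\to M$ are homotopic.

Keep $x$ fixed, and move $y$ by the flow of $-\nabla_yE$. For $a<4$, \eqref{far} shows that the compact set $D_a=\{d\leq\pi,\ E\leq a\}$ lies in $D$ and is preserved by the flow. For each $\varepsilon>0$, \eqref{nocrit} bounds $|\nabla_yE|$ away from zero on $D_a\cap\{E\geq\varepsilon\}$. Hence $E$ tends to zero along the flow, uniformly on $D_a$. Since $E$ vanishes on $D_a$ only along the diagonal, $d$ also tends to zero uniformly.

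Every point of $D$ has a neighbourhood contained in some $D_a$. The flow therefore extends continuously to time $\infty$, where it gives the first projection. At time $0$ it gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tpp}]
Again we may assume that $R<\sqrt2$, and put $X=f(M)$. Parts (i) and (iii) follow from Lemmas \ref{simplex}, \ref{lem:greedy} and \ref{lem:ring} exactly as before, and so does the fact that $X$ has diameter $2$ in case (ii). In that case Lemma \ref{bow} shows that the geodesics of $X$ are unit circles. By Theorem \ref{LS}, $X$ is a model, and its rank is $c$ by Theorem \ref{main}(ii).
\end{proof}

The two-piece property was used only for \eqref{ND}. Without it, the half-space associated with $x$ may also cut out pieces of $M$ that are intrinsically far from $x$, and we have no control over their topology. This is what separates Theorem \ref{tpp} from a complete answer to Petrunin's question.

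\section{The critical variance of a Gaussian process}
\label{sec:gauss}

Let $Z$ be a smooth, centred Gaussian process of unit variance on a closed manifold $M$, with covariance $C$. Its critical variance is
\[
\sigma^2(Z)\ =\ \sup_{x\neq y}\frac{\Var\big(Z(y)\mid Z(x),\nabla Z(x)\big)}{(1-C(x,y))^2}.
\]
When the tail of $\sup Z$ at level $u$ is approximated by a mean Euler characteristic, the error bound of Taylor, Takemura and Adler \cite{TTA} has the form $\exp(-(\beta+o(1))u^2)$, with $\beta=\frac12(1+\sigma^{-2}(Z))$. Since Theorem \ref{main} does not involve the ambient dimension, it places a topological limit on this exponent.

We use the following result of Adler, Krishnan, Taylor and Weinberger \cite{AKTW}. Suppose that $M$ is connected and oriented, that $Z$ has $C^3$ paths and a positive definite covariance, that its $2$-jet is nondegenerate at every point, and that $\sigma^2(Z)<\infty$. Take $k$ independent copies of $Z$, and normalise the resulting vector to have unit length. Then, almost surely, for large $k$ this embeds $M$ as a submanifold $M_k\subset S^{k-1}$, and
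\begin{equation}\label{limit}
s_k\ :=\ \sup_{x\neq y\in M_k}\frac{|\Pi_xy|^2}{(1-\langle x,y\rangle)^2}\ \longrightarrow\ \sigma^2(Z).
\end{equation}
Here $\Pi_x$ is the projection onto the normal space of $M_k$ within the sphere, and $s_k$ is the squared cotangent of the spherical reach.

\begin{corollary}
Under these conditions, if $\cat(M)\geq c\geq2$, then
\[
\sigma^2(Z)\ \geq\ \frac{c-1}{c+1},\qquad\text{and so}\qquad\beta\ \leq\ \frac{c}{c-1}.
\]
\end{corollary}

\begin{proof}
For $x,y\in M_k$, the component of $y-x$ orthogonal to $T_xM_k$ is $\Pi_xy-(1-\langle x,y\rangle)x$, while $\frac12|y-x|^2=1-\langle x,y\rangle$. By (F3), the dilate of $M_k$ by the factor $\sqrt{1+s_k}$ has reach at least $1$. Theorem \ref{main}(i) gives $1+s_k\geq\rho_c^2$, and we let $k\to\infty$ in \eqref{limit}.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{bow}]
The curve $\gamma'$ moves on the unit sphere with speed at most one, and so
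\[
\langle\gamma'(s),\gamma'(t)\rangle\ \geq\ \cos(s-t),\qquad s,t\in[0,\pi].
\]
Integrating over $s\in[0,t]$ gives the second inequality of the lemma. For the first, put $e=\gamma'(\pi/2)$. Then
\[
|\gamma(\pi)-\gamma(0)|\ \geq\ \int_0^\pi\langle\gamma'(s),e\rangle\,ds\ \geq\ \int_0^\pi\sin s\,ds\ =\ 2.
\]

If equality holds, then $\langle\gamma'(s),e\rangle=\sin s$ for all $s$. The vectors $u=\gamma'(0)$ and $u'=\gamma'(\pi)$ are therefore orthogonal to $e$, and $\gamma'$ runs at unit speed along the quarter great circles from $u$ to $e$ and from $e$ to $u'$. Integrating, $\gamma(\pi)-\gamma(0)=2e+u+u'$. This has length $2$ only if $u'=-u$, in which case $\gamma'(t)=(\cos t)u+(\sin t)e$ throughout.
\end{proof}

\end{document}
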